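\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newenvironment{pf}{\proof[\proofname]}{\endproof}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Galois groups of sparse polynomial systems]{Galois groups of sparse polynomial systems with arbitrary supports}
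\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA_1,\dots,\cA_n$ be any finite subsets of $\Z^n$ with positive mixed volume. We determine the Galois group of the general polynomial system with these supports. A permutation of the roots lies in this group if and only if it preserves the multiplicative relations among the coordinates of the roots and the values of certain facial resultants. We find all these relations, and so describe the group and its order in terms of the supports alone. In addition, we obtain a closed formula for the group of an irreducible system and compute the Galois group over the rational numbers.
\end{abstract}

\maketitle

\section{Introduction}

The roots of a sparse polynomial system are governed by the convex geometry of its exponents. Let $\cA_1,\dots,\cA_n$ be finite subsets of $M=\Z^n$ and consider the system
\begin{equation}\label{E:system}
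f_i(x)=\sum_{a\in\cA_i}c_{i,a}x^a=0,\qquad 1\leq i\leq n.
\end{equation}
For general coefficients, the number of its roots in $(\C^*)^n$ is the normalized mixed volume of the Newton polytopes \cite{Be}. When the coefficients travel along a loop, the roots are permuted. These permutations form a group $G$, which is also the Galois group of \eqref{E:system} over the field of rational functions in the $c_{i,a}$, see \cite{Ha}.

For special coefficients, roots may be lost at infinity. Bihan and Soprunov \cite{BS} used essential collections of faces to decide when shrinking the Newton polytopes lowers the mixed volume, and hence forces such a loss. (For the corresponding question on convex bodies, see \cite{vHW}.) We show here that the faces along which roots escape control much more than the root count. Our goal is to determine the group $G$ for all supports, see Theorem~\ref{T:main} and Theorem~\ref{T:model}.

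The study of $G$ began with the work of Esterov and Gusev \cite{EG} on solvability by radicals. Call the supports \emph{reduced} if their differences generate $M$, and \emph{irreducible} if \eqref{E:system} has no proper subsystem that becomes square after a monomial change of variables. Esterov \cite{Es} proved that $G$ is the symmetric group when both conditions hold. When one of them fails, the system can be solved in stages \cite{BRSY} and $G$ embeds in a wreath product. Esterov and Lang \cite{EL1} discovered that $G$ may be smaller than this wreath product, even for irreducible supports. They characterized equality for a large class of irreducible supports, and in \cite{EL2} they treated triangular systems in two variables. To our knowledge the general problem has remained open; see the survey \cite{SY}.

For irreducible supports the answer is a single formula. Let $N\subset M$ be the lattice generated by the differences. The roots form $d$ free orbits of the finite group $\Gamma=\Hom(M/N,\C^*)$, and we prove in Corollary~\ref{C:irred} that
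$$G=\{(\gamma_1,\dots,\gamma_d;\pi)\in\Gamma\wr\mathfrak S_d\ |\ \gamma_1\cdots\gamma_d\in E\}.$$
Here $E\subset\Gamma$ is generated by explicit sums of facet normals, weighted by lattice indices and mixed volumes of faces.

A general collection of supports splits into irreducible blocks. Each block has to be solved many times, once for every relevant solution of the earlier blocks, and all these copies share the same coefficients. We show that the copies interact in only one way: through the formula expressing the product of their roots in terms of facial resultants. This yields a membership criterion for $G$, a normal series, and a formula for its order (Theorem~\ref{T:main}). In this generality $G$ is given by a finite recursive construction with lattices (Theorem~\ref{T:model}). The Galois group over $\Q$ follows (Corollary~\ref{C:Q}). We work in characteristic zero throughout.

Several ideas in the proof come from earlier work. Combining transitivity on pairs with a single transposition is the method of Harris \cite{Ha}, applied to sparse systems in \cite{Es}. The product of the roots, with its weighted normals, was identified as an obstruction in \cite{EL1}. The new steps are the separation of the different copies of a block by the normal vectors of their discriminants (Section~\ref{S:refl}), and an induction showing that there are no further obstructions (Section~\ref{S:main}).

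\section{Preliminaries}

Here we fix notation, recall the formula for the product of the roots, and split a system into blocks. We write $[n]=\{1,\dots,n\}$. A point of the torus over a field $F$ is a homomorphism $x\colon M\to F^*$, $m\mapsto x^m$. Translating a support does not change the roots, so we assume that $0\in\cA_i$ for all $i$.

\subsection*{Mixed Volume and Essential Collections}
For $I\subset[n]$ let $M_I$ be the lattice generated by the $\cA_i$ with $i\in I$. Let $\MV$ denote the mixed volume of the convex hulls, normalized to be $1$ on copies of a unimodular simplex. It is positive exactly when the collection is \emph{essential}, that is, when $\rk M_I\geq|I|$ for all $I$; see \cite[Section 2]{BS}. We assume this from now on. The collection is \emph{reduced} if $M_{[n]}=M$, and \emph{irreducible} if $\rk M_I>|I|$ for all non-empty proper $I\subset[n]$.

For non-zero $u\in\Hom(M,\Z)$ let $\cA_i^u$ be the subset of $\cA_i$ on which $u$ is minimal, and let $f_i^u$ be the corresponding part of $f_i$. A system is \emph{non-degenerate} if none of the systems $f^u=(f_1^u,\dots,f_n^u)$ has a root in the torus.

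\begin{Th}\cite{Be}\label{T:BKK}
Counted with multiplicity, a system has at most $\MV(\cA_1,\dots,\cA_n)$ isolated roots, and a non-degenerate system has exactly this many. A general system is non-degenerate and its roots are simple.
\end{Th}

\subsection*{Facial Resultants}
Let $u$ be primitive, and let $M_J^u$ be the lattice generated by the differences within the sets $\cA_i^u$, $i\in J$. We use the following facts from \cite[Section 1]{St}. The closure of the set of coefficients for which $f^u$ has a root is irreducible, of codimension $\max_J(|J|-\rk M_J^u)\geq 1$. Suppose this number is $1$, which happens for finitely many $u$. Then there is a unique minimal $J$ with $\rk M^u_J=|J|-1$. The hypersurface is the closure of the set where the $f_i^u$, $i\in J$, have a common root. Its equation $R_u$ is an absolutely irreducible integer polynomial, which involves exactly the coefficients of the $f_i^u$ with $i\in J$.

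Let $\overline{M}{}_J^u$ be the saturation of $M_J^u$ in $M$. Define $\nu_u$ as the index $[\overline{M}{}^u_J:M^u_J]$ times the mixed volume of the images of the remaining faces, translated into $\ker u$, in $(\ker u)/\overline{M}{}^u_J$. The mixed volume in rank zero is $1$. Let $\cR$ be the set of the \emph{facial resultants} $R_u$, with signs fixed once and for all. For $R\in\cR$ put
\begin{equation}\label{E:eR}
e_R=\sum_{u\,:\,R_u=R}\nu_u\,u\ \in\Hom(M,\Z).
\end{equation}
The next result generalizes Vieta's formula. It goes back to \cite{PS,Kh1}.

\begin{Th}\cite[Corollary 1.3, Proposition 3.13]{DS}\label{T:Vieta}
There is a character $\varepsilon\colon M\to\{\pm1\}$ such that the roots of a general system satisfy
\begin{equation}\label{E:Vieta}
\prod_{x}x^m=\varepsilon(m)\prod_{R\in\cR}R^{\la e_R,m\ra}\qquad\text{for all }m\in M.
\end{equation}
\end{Th}

\begin{Rem}
A single coefficient $c_{i,a}$ is a facial resultant exactly when, for some $u$, we have $\cA_i^u=\{a\}$ and the other $n-1$ faces are essential. By \cite[Proposition 3.2]{BS}, this means that deleting $a$ from $\cA_i$ strictly lowers the mixed volume. The sum \eqref{E:eR} then runs over all normals that witness the strict inequality.
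\end{Rem}

\subsection*{Blocks}
From now on the $c_{i,a}$ are independent variables. Let $K=\C(c)$, let $\Omega$ be an algebraic closure of $K$, and let $S\subset\Hom(M,\Omega^*)$ be the set of roots of \eqref{E:system}. Thus $G=\Gal(K(S)/K)\subset\Sym(S)$.

Choose a maximal chain $\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_r=[n]$ of sets with $\rk M_{I_j}=|I_j|$. The sets $B_j=I_j\setminus I_{j-1}$ are the \emph{blocks}. Let $U_j$ be the saturation of $M_{I_j}$ in $M$, and put
$$M_j=M_{B_j},\qquad \Lambda_j=M_j\cap U_{j-1}.$$
Since $M_j/\Lambda_j$ is torsion-free, we may fix a splitting $M_j=\Lambda_j\oplus N_j$, written $a=\lambda(a)+\bar a$. Then $\rk N_j=|B_j|$, and $U_{j-1}\oplus N_j$ has finite index in $U_j$. The projections $\bar\cA_i\subset N_j$, $i\in B_j$, form a reduced collection, which is irreducible by the maximality of the chain. Let $d_j$ be its mixed volume and $\cR_j$ its set of facial resultants.

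For a character $\chi$ of $\Lambda_j$, consider the system $f^\chi$ on the torus of $N_j$ given by
$$f_i^\chi(w)=\sum_{a\in\cA_i}c_{i,a}\,\chi^{\lambda(a)}\,w^{\bar a},\qquad i\in B_j.$$
For $R\in\cR_j$ let $R^\chi$ be the value of $R$ at the coefficients of $f^\chi$. These coefficients are independent linear forms in the $c_{i,a}$, so $R^\chi$ is an absolutely irreducible polynomial in the $c_{i,a}$, $i\in B_j$.

Let $K_j=\C(c_{i,a}:i\in I_j)$, and let $S_j\subset\Hom(U_j,\Omega^*)$ be the set of common roots of the $f_i$ with $i\in I_j$. By Theorem~\ref{T:BKK}, it is finite and algebraic over $K_j$. Put
$$X_j=\{y|_{\Lambda_j}\ |\ y\in S_{j-1}\}.$$
For $\chi\in X_j$ the coefficients of $f^\chi$ are algebraically independent over $\overline{K}_{j-1}$. Hence $f^\chi$ has exactly $d_j$ roots, which we denote by $w_{\chi,1},\dots,w_{\chi,d_j}$.

\begin{Lemma}\label{L:roots}
A character $x$ of $U_j$ lies in $S_j$ if and only if $y=x|_{U_{j-1}}$ lies in $S_{j-1}$ and $x|_{N_j}=w_{\chi,s}$ for some $s$, where $\chi=y|_{\Lambda_j}$. Every such pair $(y,w_{\chi,s})$ occurs. In particular, the restriction $S\to S_j$ is surjective.
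\end{Lemma}

\begin{pf}
For $i\in B_j$ we have $f_i(x)=f_i^\chi(x|_{N_j})$. Since $\Omega^*$ is divisible, every character of $U_{j-1}\oplus N_j$ extends to $U_j$.
\end{pf}

Let $R=R_u\in\cR_j$ have index set $J$, and let $\cA_i^u\subset\cA_i$ be the preimage of $\bar\cA_i^u$. Let $M_R$ be generated by the differences within the $\cA_i^u$, $i\in J$, and put $\Lambda_R=M_R\cap\Lambda_j$. Choose a monomial $\prod c_{i,a}^{k_{i,a}}$ occurring in $R^\chi$, which does not depend on $\chi$, and set $\lambda_R=\sum k_{i,a}\lambda(a)$.

\begin{Lemma}\label{L:prop}
Let $R,R'\in\cR_j$. The polynomials $R^\chi$ and $R'^{\chi'}$ are proportional if and only if $R=R'$ and $\chi=\chi'$ on $\Lambda_R$. In that case $R^\chi/\chi^{\lambda_R}=R^{\chi'}/\chi'^{\lambda_R}$.
\end{Lemma}

\begin{pf}
The variables occurring in $R^\chi$ determine $J$ and the faces indexed by $J$, and therefore $R$. The hypersurface $R^\chi=0$ is the closure of the union of the linear spaces
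$$L_x=\Big\{c\ \Big|\ \sum_{a\in\cA_i^u}c_{i,a}x^a=0\text{ for }i\in J\Big\},$$
where $x$ runs over the characters of $M_j$ extending $\chi$. The space $L_x$ depends only on $x|_{M_R}$, and these restrictions are all the characters of $M_R$ that agree with $\chi$ on $\Lambda_R$. So $\chi|_{\Lambda_R}$ determines the hypersurface.

Conversely, a general point of the hypersurface lies in some $L_x$, and the tangent hyperplane there contains $L_x$. The normal vector thus has entries $\mu_ix^a$ for $i\in J$, $a\in\cA_i^u$. Here $\mu_i\neq0$, because $R$ involves the coefficients of $f_i^u$. Ratios of these entries recover $x|_{M_R}$, hence $\chi|_{\Lambda_R}$. For the last claim, compare the coefficients of the chosen monomial.
\end{pf}

\section{Reflections}\label{S:refl}

This section contains the geometric part of the proof. We fix one block with $d_j\geq2$ and drop the index $j$. Put $b=|B|$, and let $N_J$ be the lattice generated by the $\bar\cA_i$, $i\in J$. Let $\cC$ be the complex vector space of coefficients $(c_{i,a})_{i\in B}$. In this section $X$ is an arbitrary finite subset of $\Hom(\Lambda,\C^*)$.

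Fix $\ell\geq1$ and consider the tori $T=\Hom(N,\C^*)$ and $\tilde T=\Hom(\frac1\ell N,\C^*)$. Let $\Gamma_\ell$ be the kernel of the covering $\tilde T\to T$. A \emph{lifted root} of $f^\chi$ is a point of $\tilde T$ lying over a root.

Let $\cC^\circ\subset\cC$ be the Zariski open set where every $f^\chi$, $\chi\in X$, has $d$ simple roots and no $R^\chi$ vanishes. Over $\cC^\circ$ we take the disjoint union of the sets of lifted roots of all the $f^\chi$ and the sets of $\ell$-th roots of all the $R^\chi$. This is a finite covering. Its monodromy group $\mathcal G$ is the Galois group over $\C(\cC)$ of the field generated by these algebraic functions.

\begin{Def}
Let $z,z'$ be lifted roots of the same $f^\chi$, lying over different roots. The \emph{reflection} $\tau_{z,z'}$ exchanges $\gamma z$ and $\gamma z'$ for every $\gamma\in\Gamma_\ell$, and fixes all other points in the fiber of the covering.
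\end{Def}

\begin{Prop}\label{P:refl}
The group $\mathcal G$ contains all reflections.
\end{Prop}

The proof rests on two lemmas about a single $\chi$.

\begin{Lemma}\label{L:pairs}
The group $\mathcal G$ is transitive on the ordered pairs of lifted roots of $f^\chi$ lying over different roots. Moreover, for general $c$ and every $i\in B$, the map $w\mapsto(w^a)_{a\in\bar\cA_i}$ is injective on the roots of $f^\chi$.
\end{Lemma}

\begin{pf}
Stratify the set of $(c,z,z')\in\cC\times\tilde T^2$ with $f^\chi(z)=f^\chi(z')=0$ by
$$J=\{i\in B\ |\ z^a=z'^a\text{ for all }a\in\bar\cA_i\}.$$
The pairs $(z,z')$ with a given $J$ form a set of dimension at most $2b-\rk N_J$. Since $0\in\bar\cA_i$, such a pair imposes one linear condition on $f_i$ for $i\in J$, and two for $i\notin J$. So the stratum has dimension at most $\dim\cC+|J|-\rk N_J$.

By irreducibility of the collection, only $J=\emptyset$ and $J=B$ occur for general $c$. The case $J=B$ means that $z$ and $z'$ lie over the same root, which gives the second claim. The stratum $J=\emptyset$ is a vector bundle over an open subset of $\tilde T^2$. It is therefore irreducible, which gives the first claim.
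\end{pf}

\begin{Lemma}\label{L:disc}
There is an irreducible hypersurface $\Delta_\chi\subset\cC$ with the following properties.
\begin{enumerate}
\item Outside $\Delta_\chi$ and a subvariety of codimension at least two, $f^\chi$ has no singular root.
\item For general $c\in\Delta_\chi$, the roots of $f^\chi$ are one double root $w$ and $d-2$ simple roots.
\item At such a point the relation $\sum_{i\in B}\mu_i\,df_i^\chi(w)=0$ is unique up to scaling, and all $\mu_i$ are non-zero. The normal vector of $\Delta_\chi$ is $(\mu_ix^a)_{i\in B,\,a\in\cA_i}$, where $x=(\chi,w)$ is regarded as a character of $\Lambda\oplus N$.
\end{enumerate}
\end{Lemma}

\begin{pf}
View $\xi\in\Hom(N,\C)$ as an invariant vector field on $T$. Consider the triples $(c,w,[\xi])$ with $\xi\neq0$ and $f^\chi(w)=\partial_\xi f^\chi(w)=0$. Stratify them by the set $J$ of those $i$ for which $\xi$ vanishes on $\bar\cA_i$. Then $J\neq B$. Counting as before, the stratum has dimension at most $\dim\cC-1+|J|-\rk N_J$. The stratum $J=\emptyset$ is irreducible, and all others have dimension at most $\dim\cC-2$. Hence the closure of the set of systems with a singular root has at most one component of codimension one.

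Fix $i\in B$ and general coefficients for the other equations. These equations define a smooth complete intersection curve $Y\subset T$, with $Y=T$ if $b=1$. This curve is irreducible by Khovanskii's theorem \cite{Kh2}, which states that a general complete intersection is irreducible when $\rk N_J>|J|$ for every non-empty set $J$ of its equations.

Map $Y$ to projective space by the monomials in $\bar\cA_i$. By Lemma~\ref{L:pairs}, a general hyperplane pulls back to $d$ points with distinct images. So the map is birational onto a curve of degree $d\geq2$. In characteristic zero, the tangent hyperplanes of an irreducible curve other than a line form a hypersurface. A general one is simply tangent at one point, is transverse elsewhere, and avoids any given finite set; this is a standard consequence of biduality \cite[Chapter 1]{GKZ}.

Thus the systems with one double root and $d-2$ simple roots form a set of codimension one. It is dense in the unique component of codimension one, which we call $\Delta_\chi$. This proves (1) and (2).

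Since $Y$ is a smooth complete intersection, the differentials of the equations other than $f_i^\chi$ are independent at $w$. So $\mu$ is unique up to scaling and $\mu_i\neq0$. As $\Delta_\chi$ does not depend on $i$, all the $\mu_i$ are non-zero at a general point. Finally, differentiate the identities $f_i^\chi(w(c))=0$ along $\Delta_\chi$, multiply by $\mu_i$, and add. The terms involving the variation of $w$ cancel, leaving $\sum_{i,a}\mu_ix^a\,dc_{i,a}=0$.
\end{pf}

\begin{proof}[Proof of Proposition~\ref{P:refl}]
The sets $\cA_i$ contain $0$ and generate $\Lambda\oplus N$. By Lemma~\ref{L:disc}(3), the normal vector of $\Delta_\chi$ at a general point therefore determines $x$, and hence $\chi$. So $\Delta_\chi\neq\Delta_{\chi'}$ whenever $\chi\neq\chi'$.

For $\chi'\in X$ and $u\neq0$, consider the closure of the set where the facial system $(f^{\chi'})^u$ has a root. There are finitely many such sets. Each is a proper irreducible subvariety of $\cC$, and its definition omits at least one coefficient. The normal vector of $\Delta_\chi$ has no zero entry, so none of these sets contains $\Delta_\chi$.

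Now let $c$ be a general point of $\Delta_\chi$. No $R^{\chi'}$ vanishes at $c$, including for $\chi'=\chi$. For $\chi'\neq\chi$, the system $f^{\chi'}$ is non-degenerate and has no singular root, so it has $d$ simple roots.

Choose $i\in B$ and add a small number $\eta$ to $c_{i,0}$. Near the double root $w$, the other equations of $f^\chi$ define a smooth curve on which $f_i^\chi$ has a double zero. As $\eta$ goes once around $0$, the two roots near $w$ are exchanged. The covering $\tilde T\to T$ is trivial near $w$, so their lifts are exchanged within each sheet. All other points of the fiber are holomorphic in $\eta$ at $0$ and return to their places. Hence $\mathcal G$ contains some reflection $\tau_{z,z'}$ belonging to $\chi$.

Every $g\in\mathcal G$ commutes with $\Gamma_\ell$, so $g\tau_{z,z'}g^{-1}=\tau_{gz,gz'}$. By Lemma~\ref{L:pairs}, we obtain all reflections belonging to $\chi$.
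\end{proof}

\section{The main criterion}\label{S:main}

We return to the whole system. For $x\in S$ and $R\in\cR_j$ write $R(x)=R^\chi\in\Omega^*$, where $\chi=x|_{\Lambda_j}$.

\begin{Def}
A \emph{multiplicative relation} is an identity in $\Omega$ of the form
\begin{equation}\label{E:relation}
\prod_{x\in S}\Big(x^{m_x}\prod_{j=1}^r\prod_{R\in\cR_j}R(x)^{\alpha_{R,x}}\Big)=\zeta,
\end{equation}
with $m_x\in M$, $\alpha_{R,x}\in\Z$ and $\zeta\in\C^*$. A permutation $\sigma$ of $S$ \emph{preserves} it if \eqref{E:relation} still holds, with the same $\zeta$, when every $x^{m_x}$ and $R(x)$ is replaced by $\sigma(x)^{m_x}$ and $R(\sigma(x))$.
\end{Def}

Let $\Pi_j\subset\Omega^*$ be the group generated by $\C^*$, the $x^m$ with $m\in U_j$, and the $R(x)$ with $R\in\cR_1\cup\dots\cup\cR_j$, where $x$ runs over $S$. In particular, $\Pi_0=\C^*$. Let $\Pi_j^0$ be generated by $\Pi_{j-1}$, the $x^m$ with $m\in M_j$, and the $R(x)$ with $R\in\cR_j$. Since $U_{j-1}+M_j$ has finite index in $U_j$, the index $[\Pi_j:\Pi_j^0]$ is finite.

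Here is our main result.

\begin{Th}\label{T:main}
Let $\cA_1,\dots,\cA_n$ be any essential collection. A permutation of the roots belongs to $G$ if and only if it preserves all multiplicative relations. The group $G$ has a normal series with quotients $(\mathfrak S_{d_j})^{X_j}$ and $\Hom(\Pi_j/\Pi_j^0,\C^*)$ for $1\leq j\leq r$. In particular,
\begin{equation}\label{E:order}
|G|=\prod_{j=1}^r (d_j!)^{|X_j|}\,[\Pi_j:\Pi_j^0].
\end{equation}
\end{Th}

Put $F_j=K_j(\Pi_j)=K_j(S_j)$ and $F_j^0=K_j(\Pi_j^0)$. Call a subgroup $\Pi\subset F^*$ \emph{saturated} in the field $F$ if it contains every element of $F$ that has a positive power in $\Pi$. The theorem will follow from the next proposition, in which part (4) drives the induction.

\begin{Prop}\label{P:tower}
For $1\leq j\leq r$ the following hold.
\begin{enumerate}
\item The Galois group of $F_j^0$ over $F_{j-1}K_j$ is $(\mathfrak S_{d_j})^{X_j}$.
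\item The group $\Pi_j^0/\Pi_{j-1}$ is free abelian. A basis consists of one $R^\chi$ for each pair $(R,\chi|_{\Lambda_R})$ with $R\in\cR_j$, $\chi\in X_j$, together with the $w_{\chi,s}^m$, where $\chi\in X_j$, $s<d_j$, and $m$ runs over a basis of $N_j$.
\item The Galois group of $F_j$ over $F_j^0$ is $\Hom(\Pi_j/\Pi_j^0,\C^*)$.
\item The group $\Pi_j$ is saturated in $F_j$.
\end{enumerate}\end{Prop}

\begin{pf}
Part (4) is trivial for $j=0$; assume it for $j-1$. Write $d=d_j$ and $F=F_{j-1}K_j$. Thus $F$ is the field of rational functions over $F_{j-1}$ in the coefficients of the block $B_j$, and $F_j^0$ is generated over $F$ by the $w_{\chi,s}$.

Let $\Bbbk\subset\Omega$ be the algebraic closure of $F_{j-1}$. It has characteristic zero and the cardinality of the continuum, so it is isomorphic to $\C$. Such an isomorphism turns $X_j$ into a finite set of distinct complex characters. Hence, if $d\geq2$, Proposition~\ref{P:refl} shows that every reflection, for every $\ell$, is induced by an automorphism of $\Omega$ over $\Bbbk F$. The reflections induce all transpositions among the roots of each $f^\chi$, so (1) follows. For $d=1$, part (1) is trivial.

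By Lemma~\ref{L:prop} and \eqref{E:Vieta}, the elements listed in (2) generate $\Pi_j^0$ modulo $\Pi_{j-1}$. Denote the chosen polynomials $R^\chi$ by $\rho_1,\dots,\rho_t$. Suppose that $\theta\in F_j^0$ and $\ell\geq1$ satisfy
\begin{equation}\label{E:power}
\theta^\ell=p\,\prod_{h=1}^t\rho_h^{\alpha_h}\prod_{\chi\in X_j}\prod_{s<d}w_{\chi,s}^{m_{\chi,s}},\qquad p\in\Pi_{j-1},\ \ \alpha_h\in\Z,\ \ m_{\chi,s}\in N_j.
\end{equation}
We claim that all $m_{\chi,s}$ and $\alpha_h$ are divisible by $\ell$, and that $\theta\in\Pi_j^0$.

Choose lifts $z_{\chi,s}$ of the $w_{\chi,s}$ to $\frac1\ell N_j$, and choose $\ell$-th roots of the $\rho_h$. Up to a factor in $\Bbbk^*$, the element $\theta$ equals
$$\prod_h(\rho_h^{1/\ell})^{\alpha_h}\prod_{\chi}\prod_{s<d}z_{\chi,s}^{m_{\chi,s}/\ell}.$$
Fix $\chi$, $s<d$ and $\gamma\in\Gamma_\ell$. Apply first the reflection exchanging $z_{\chi,s}$ with $z_{\chi,d}$, and then the one exchanging $z_{\chi,s}$ with $\gamma z_{\chi,d}$. The composition multiplies $z_{\chi,s}$ by $\gamma^{-1}$ and $z_{\chi,d}$ by $\gamma$. It fixes all the other lifts and the $\rho_h^{1/\ell}$. It acts trivially on $F_j^0$, so it fixes $\theta$. Hence $\gamma^{m_{\chi,s}/\ell}=1$ for every $\gamma\in\Gamma_\ell$, that is, $m_{\chi,s}\in\ell N_j$.

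After dividing $\theta$ by an element of $\Pi_j^0$, we may assume that all $m_{\chi,s}$ vanish. Then $\theta$ is fixed by every reflection, so $\theta\in F$ by (1). The $\rho_h$ are pairwise non-proportional irreducible polynomials over $F_{j-1}$. By unique factorization, $\ell$ divides each $\alpha_h$, and $\theta=\theta'\prod\rho_h^{\alpha_h/\ell}$ with $\theta'\in F_{j-1}$ and $\theta'^\ell=p$. The induction hypothesis gives $\theta'\in\Pi_{j-1}$, and the claim is proved.

Taking $\theta=1$ and letting $\ell$ be arbitrary, we see that the generators in (2) are independent modulo $\Pi_{j-1}$. This proves (2). The claim also says that $\Pi_j^0$ is saturated in $F_j^0$. In particular, $\Pi_j\cap F_j^0=\Pi_j^0$. The field $F_j^0$ contains all roots of unity and $F_j=F_j^0(\Pi_j)$, so Kummer theory gives (3).

Finally, let $\theta\in F_j$ have a power in $\Pi_j$. Then it has a power in $\Pi_j^0\subset F_j^0$, so $g\mapsto g(\theta)/\theta$ is a character of $\Gal(F_j/F_j^0)$. By (3), this character equals $g\mapsto g(p)/p$ for some $p\in\Pi_j$. Then $\theta/p$ lies in $F_j^0$ and has a power in $\Pi_j^0$. Hence $\theta/p\in\Pi_j^0$, which proves (4).
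\end{pf}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The fields $F_j^0K\subset F_jK$ form a tower of Galois extensions of $K$ ending in $K(S)$. Adjoining the independent coefficients of later blocks does not change Galois groups. So Proposition~\ref{P:tower} gives the normal series and \eqref{E:order}.

Let $G'$ be the set of permutations that preserve all multiplicative relations. Clearly $G\subset G'$. A permutation $\sigma$ lies in $G'$ exactly when the rules $x^m\mapsto\sigma(x)^m$ and $R(x)\mapsto R(\sigma(x))$ define an endomorphism of $\Pi_r$ that is the identity on $\C^*$. Therefore $G'$ is closed under composition and is a group. It acts faithfully on $\Pi_r$ and preserves every $\Pi_j$ and $\Pi_j^0$.

An element of $G'$ that is trivial on $\Pi_{j-1}$ preserves $x|_{\Lambda_j}$ for every $x\in S$. So it fixes the $R^\chi$ and, for each $\chi\in X_j$, permutes $w_{\chi,1},\dots,w_{\chi,d_j}$. This leaves at most $(d_j!)^{|X_j|}$ possibilities for its action on $\Pi_j^0$.

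If $\sigma\in G'$ is trivial on $\Pi_j^0$, then $p\mapsto\sigma(p)/p$ is a homomorphism from the finite group $\Pi_j/\Pi_j^0$ to $\Omega^*$. This leaves at most $[\Pi_j:\Pi_j^0]$ possibilities for its action on $\Pi_j$. Comparing with \eqref{E:order}, we get $|G'|\leq|G|$. Hence $G'=G$.
\end{proof}

\section{Description in terms of the supports}

To apply Theorem~\ref{T:main} one has to know the sets $X_j$ and the multiplicative relations. Proposition~\ref{P:tower}(2) allows us to find them without solving the system: we replace the basis elements by formal symbols and impose \eqref{E:Vieta}.

We construct divisible abelian groups $D_j$, written additively, and finite sets $\mathsf S_j\subset\Hom(U_j,D_j)$. Start with $D_0=\Q/\Z$ and $\mathsf S_0=\{0\}$. Given $\mathsf S_{j-1}$, let $\mathsf X_j$ be the set of restrictions of its elements to $\Lambda_j$. Introduce a symbol $[R,\kappa]$ for each $R\in\cR_j$ and each restriction $\kappa$ of an element of $\mathsf X_j$ to $\Lambda_R$. Put
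$$D_j=D_{j-1}\ \oplus\ \bigoplus_{(R,\kappa)}\Q\,[R,\kappa]\ \oplus\bigoplus_{\chi\in\mathsf X_j,\ s<d_j}N_j\otimes\Q .$$
For $s<d_j$ let $\mathsf w_{\chi,s}\colon N_j\to D_j$ be the inclusion into the summand $(\chi,s)$. Define
\begin{align*}
\mathsf R(\chi)&=[R,\chi|_{\Lambda_R}]+\chi(\lambda_R),\\
\mathsf w_{\chi,d_j}(m)&=\varepsilon_j(m)+\sum_{R\in\cR_j}\la e_R,m\ra\,\mathsf R(\chi)-\sum_{s<d_j}\mathsf w_{\chi,s}(m).
\end{align*}
Here $\varepsilon_j(m)\in\{0,\frac12\}$ records the sign in \eqref{E:Vieta} for the block $B_j$. Finally, let $\mathsf S_j$ consist of all homomorphisms $x\colon U_j\to D_j$ such that $x|_{U_{j-1}}\in\mathsf S_{j-1}$ and $x|_{N_j}=\mathsf w_{\chi,s}$ for some $s$, where $\chi=x|_{\Lambda_j}$. This construction is finite and depends only on the supports.

\begin{Th}\label{T:model}
There is an injective homomorphism $\iota\colon D_r\to\Omega^*$ with $\iota^{-1}(\C^*)=\Q/\Z$ that carries $\mathsf S_r$ onto $S$, each $\mathsf X_j$ onto $X_j$, and each $\mathsf R(\chi)$ to the corresponding $R^\chi$.

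Consequently, $G$ is the group of permutations of $\mathsf S_r$ that preserve every integer linear relation, with right-hand side in $\Q/\Z$, among the elements $x(m)$ and $\mathsf R(x|_{\Lambda_j})$, $x\in\mathsf S_r$.
\end{Th}

\begin{pf}
On $D_0$ put $\iota(q)=e^{2\pi\sqrt{-1}\,q}$. Suppose that $\iota$ has the stated properties on $D_{j-1}$, and that every element of $\iota(D_{j-1})$ has a power in $\Pi_{j-1}$. We identify $\mathsf X_j$ with $X_j$.

Send $[R,\chi|_{\Lambda_R}]$ to $R^\chi/\chi^{\lambda_R}$, which is well defined by Lemma~\ref{L:prop}. For $s<d_j$ send $\mathsf w_{\chi,s}(m)$ to $w_{\chi,s}^m$. Extend to $D_j$ using the divisibility of $\Omega^*$. Then $\mathsf R(\chi)$ goes to $R^\chi$, and by \eqref{E:Vieta} the element $\mathsf w_{\chi,d_j}(m)$ goes to $w_{\chi,d_j}^m$. Every element of $\iota(D_j)$ has a power in $\Pi_j$.

Suppose that $\iota(\delta)\in\C^*$. After clearing denominators, Proposition~\ref{P:tower}(2) shows that $\delta$ has no component in the new summands. So $\delta\in D_{j-1}$, and by induction $\delta\in\Q/\Z$. This also proves injectivity.

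The group $\iota(D_j)$ is divisible and contains all roots of unity. Hence a character of $U_j$ takes values in $\iota(D_j)$ as soon as its restriction to $U_{j-1}\oplus N_j$ does. By Lemma~\ref{L:roots}, $\iota$ carries $\mathsf S_j$ onto $S_j$. This completes the induction, and the last statement follows from Theorem~\ref{T:main}.
\end{pf}

We now record two cases in which the description collapses to a closed form.

\begin{Cor}\label{C:irred}
Let $\cA_1,\dots,\cA_n$ be irreducible and essential. Let $N=M_{[n]}$, and compute the mixed volume $d$ and the vectors $e_R$ in the lattice $N$. Let $E$ be the subgroup of $\Gamma=\Hom(M/N,\C^*)$ generated by the characters
$$m\mapsto e^{2\pi\sqrt{-1}\la e_R,m\ra},\qquad R\in\cR.$$
Then
$$G=\{(\gamma_1,\dots,\gamma_d;\pi)\in\Gamma\wr\mathfrak S_d\ |\ \gamma_1\cdots\gamma_d\in E\}.$$
In particular, $G$ is the full wreath product if and only if the $e_R$ together with $\Hom(M,\Z)$ generate $\Hom(N,\Z)$.
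\end{Cor}

\begin{pf}
There is a single block. Choose representatives $x_1,\dots,x_d$ of the $\Gamma$-orbits in $S$. A permutation $\sigma$ preserves the relations $(\gamma x)^mx^{-m}=\gamma^m$ exactly when it commutes with $\Gamma$. In that case we write $\sigma(x_s)=\gamma_sx_{\pi(s)}$.

It remains to consider relations of the form $\prod_s x_s^{m_s}\prod_R R^{\alpha_R}\in\C^*$. Raise such a relation to the power $[M:N]$, and apply \eqref{E:Vieta} and Proposition~\ref{P:tower}(2). We find that it holds if and only if all the $m_s$ equal the same $m\in M$ and $\alpha_R=-\la e_R,m\ra$ for every $R$. The $m$ that occur are those with all $\la e_R,m\ra$ integral, that is, those annihilated by $E$.

The permutation $\sigma$ multiplies the left-hand side of this relation by $(\gamma_1\cdots\gamma_d)^m$. By Theorem~\ref{T:main} and duality for finite abelian groups, $\sigma\in G$ if and only if $\gamma_1\cdots\gamma_d\in E$. For the last statement, note that $\Gamma\cong\Hom(N,\Z)/\Hom(M,\Z)$.
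\end{pf}

When $N=M$ this is Esterov's theorem \cite{Es}.

\begin{Cor}
Suppose that every lattice $M_{I_j}$ is saturated in $M$. Then $G$ consists of all permutations of $S$ that preserve, for every $j$, the two partitions of $S$ by the values of $x|_{\Lambda_j}$ and of $x|_{M_j}$. Its order is $\prod_j(d_j!)^{|X_j|}$.
\end{Cor}

\begin{pf}
Here $U_j=M_1+\dots+M_j$, so $\Pi_j=\Pi_j^0$ and the order is given by \eqref{E:order}. The group $G$ preserves the partitions. Conversely, consider a permutation that preserves them and fixes every class defined by $M_1,\dots,M_{j-1}$. It fixes each of the $|X_j|$ classes defined by $\Lambda_j$, and permutes the $d_j$ classes defined by $M_j$ inside it. So at most $\prod_j(d_j!)^{|X_j|}$ permutations preserve the partitions.
\end{pf}

The same relations determine the arithmetic Galois group.

\begin{Cor}\label{C:Q}
Let $e$ be the number of roots of unity in the group generated by all the $x^m$ and $R(x)$, and let $\zeta_e$ be a primitive $e$-th root of unity. Then the algebraic closure of $\Q$ in $\Q(c)(S)$ is $\Q(\zeta_e)$, and there is an exact sequence
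$$1\to G\to\Gal\big(\Q(c)(S)/\Q(c)\big)\to(\Z/e\Z)^*\to1.$$
\end{Cor}

\begin{pf}
The group in question is finitely generated, so $e$ is finite. The facial resultants have integer coefficients, so $\zeta_e\in\Q(c)(S)$. By Theorem~\ref{T:model}, the constant $\zeta$ in any relation \eqref{E:relation} is a root of unity, and hence a power of $\zeta_e$. Thus every automorphism over $\Q(\zeta_e)(c)$ preserves all relations, and lies in $G$ by Theorem~\ref{T:main}. The Galois groups over $\Q(\zeta_e)(c)$ and over $\C(c)$ therefore coincide, which gives both claims.
\end{pf}

\section{Examples}

The following examples show how the indices in \eqref{E:order} arise.

\begin{Ex}\label{Ex:one}
Fix $\ell\geq2$ and let
$$\cA_1=\cA_2=\cA=\{(0,0),(1,0),\dots,(\ell,0),(0,\ell),(0,-\ell)\}.$$
Then $N=\Z\times\ell\Z$, $\Gamma\cong\Z/\ell\Z$ and $d=2\ell$. In the basis dual to $(1,0),(0,\ell)$, the inner normals of the Newton triangle are $(1,0)$ and $(-1,\pm\ell)$. They are integral on $M$, so $E$ is trivial. By Corollary~\ref{C:irred}, $G$ is the complex reflection group $G(\ell,\ell,2\ell)$, which has index $\ell$ in the wreath product. This is the phenomenon found in \cite{EL1}.

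The relation responsible for it can be checked by hand. Linear elimination gives $y^\ell=\alpha(x)$ and $y^{-\ell}=\beta(x)$, where $\alpha,\beta$ have degree $\ell$ and leading coefficients $\alpha_0,\beta_0$. Multiplying over the roots of $\alpha\beta=1$, we get $(y_1\cdots y_{2\ell})^\ell=(-\alpha_0/\beta_0)^\ell$.
\end{Ex}

\begin{Ex}
Now let $t$ be a root of a general polynomial of degree $p$, and let every coefficient in Example~\ref{Ex:one} be a general polynomial of degree one in $t$. This is a system in three variables with supports $\{0,\dots,p\}\times\{(0,0)\}$ and two copies of $\{0,1\}\times\cA$. There are two blocks, with $d_1=p$, $d_2=2\ell$ and $|X_2|=p$.

For each $t$, the product $y_1\cdots y_{2\ell}$ lies in $\Pi_2^0$. So $\Pi_2/\Pi_2^0$ is generated by $p(2\ell-1)$ of the $y$-coordinates, and their $\ell$-th powers are part of the basis in Proposition~\ref{P:tower}(2). Formula \eqref{E:order} gives
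$$|G|=p!\,\big(\ell^{2\ell-1}(2\ell)!\big)^p.$$
Since $G$ embeds in $G(\ell,\ell,2\ell)\wr\mathfrak S_p$, it is this whole group.
\end{Ex}

\begin{Ex}
The lattices $\Lambda_R$ already matter for triangular systems in two variables, the setting of \cite{EL2}. Let $g$ be a general polynomial of degree $p$ and consider
$$g(t^2)=0,\qquad (a_0+a_1t^2)+(b_0+b_1t)y^2+cy^4=0.$$
Here $d_1=p$, $[\Pi_1:\Pi_1^0]=2^p$, $d_2=2$ and $|X_2|=2p$.

The facial resultants of the second block are $c$ and $R=a_0+a_1t^2$. The latter has $\Lambda_R=2\Z\times\{0\}$, so it takes only $p$ values on the $2p$ roots $t$. The group $\Pi_2$ is obtained from $\Pi_2^0$ by adjoining one root $y$ for each $t$, together with the $p$ square roots of $R/c$. Hence $[\Pi_2:\Pi_2^0]=2^{3p}$ and $|G|=2^{6p}p!$. The wreath product of the groups of the two equations has order $2^{7p}p!$. The factor $2^p$ is lost because the fibers over $t$ and $-t$ share the radical $\sqrt{R/c}$.
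\end{Ex}

\begin{thebibliography}{BRSY}

\bibitem[Be]{Be} D.~N. Bernstein, \emph{The number of roots of a system of equations}, Funct. Anal. Appl. \textbf{9} (1975), 183--185.

\bibitem[BS]{BS} F.~Bihan and I.~Soprunov, \emph{Criteria for strict monotonicity of the mixed volume of convex polytopes}, arXiv:1702.07676.

\bibitem[BRSY]{BRSY} T.~Brysiewicz, J.~I. Rodriguez, F.~Sottile, and T.~Yahl, \emph{Solving decomposable sparse systems}, Numer. Algorithms \textbf{88} (2021), 453--474.

\bibitem[DS]{DS} C.~D'Andrea and M.~Sombra, \emph{A Poisson formula for the sparse resultant}, Proc. Lond. Math. Soc. \textbf{110} (2015), 932--964.

\bibitem[Es]{Es} A.~Esterov, \emph{Galois theory for general systems of polynomial equations}, Compos. Math. \textbf{155} (2019), 229--245.

\bibitem[EG]{EG} A.~Esterov and G.~Gusev, \emph{Multivariate Abel--Ruffini}, Math. Ann. \textbf{365} (2016), 1091--1110.

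\bibitem[EL1]{EL1} A.~Esterov and L.~Lang, \emph{Sparse polynomial equations and other enumerative problems whose Galois groups are wreath products}, Selecta Math. (N.S.) \textbf{28} (2022).

\bibitem[EL2]{EL2} A.~Esterov and L.~Lang, \emph{Permuting the roots of univariate polynomials whose coefficients depend on parameters}, preprint, 2022.

\bibitem[GKZ]{GKZ} I.~M. Gelfand, M.~M. Kapranov, and A.~V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, Boston, 1994.

\bibitem[vHW]{vHW} R.~van Handel and S.~Wang, \emph{On Minkowski's monotonicity problem}, arXiv:2507.20082.

\bibitem[Ha]{Ha} J.~Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. \textbf{46} (1979), 685--724.

\bibitem[Kh1]{Kh1} A.~Khovanskii, \emph{Newton polyhedra, a new formula for mixed volume, product of roots of a system of equations}, The Arnoldfest, Fields Inst. Commun. \textbf{24}, Amer. Math. Soc., 1999, 325--364.

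\bibitem[Kh2]{Kh2} A.~Khovanskii, \emph{Newton polytopes and irreducible components of complete intersections}, Izv. Math. \textbf{80} (2016), 263--284.

\bibitem[PS]{PS} P.~Pedersen and B.~Sturmfels, \emph{Product formulas for resultants and Chow forms}, Math. Z. \textbf{214} (1993), 377--396.

\bibitem[SY]{SY} F.~Sottile and T.~Yahl, \emph{Galois groups in enumerative geometry and applications}, preprint, 2021.

\bibitem[St]{St} B.~Sturmfels, \emph{On the Newton polytope of the resultant}, J. Algebraic Combin. \textbf{3} (1994), 207--236.

\end{thebibliography}

\end{document}
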